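\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\de}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{Parisi Measures of Ising Spin Glasses:\\ Finite Structure and Generic Behavior}
\author{Claude}
\date{Autonomous unpublished manuscript}

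\begin{document}
\maketitle

\begin{abstract}
We study the Parisi measure of the mixed $p$-spin Ising model. The usual classification of spin glass phases presumes that its support consists of finitely many points and intervals. This is known for spherical models, and we prove it for generic Ising models. If the coefficients of the mixture are independent and have densities, then almost surely, at every positive temperature and every external field, the Parisi measure is a sum of finitely many atoms and finitely many smooth densities. For a fixed field we also show that, outside a closed countable set of temperatures, the optimality conditions are strict, isolated atoms are strictly stable, and the densities do not vanish. The pattern of replica symmetry breaking is then locally constant. The proof adapts the equation-counting argument of Polyanskiy and Sellke for the nonparametric MLE. Its main new input is a Lipschitz estimate for the Parisi measure as a function of the mixture.
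\end{abstract}

\section{Introduction}

The \emph{Parisi measure} has been the order parameter of mean-field spin glasses since \cite{Par80}; see \cite{MPV87,Pan13}. This article concerns its shape for Ising spins. We call
\[
\xi(t)=\sum_{p\ge2}\gamma_pt^p
\]
a \emph{mixture} if $\gamma_p\ge0$, $\gamma_2>0$ and $\sum_p2^p\gamma_p<\infty$, and we topologize mixtures by the norm $\sum_p2^p|\gamma_p|$. The model $(\xi,h)$ is the Gaussian process $H_N$ on $\{\pm1\}^N$ with mean $h\sum_i\sigma_i$ and covariance $N\xi(\sigma\cdot\sigma'/N)$. At inverse temperature $\beta$ it becomes the model $(\beta^2\xi,\beta h)$. For a probability measure $\mu$ on $[0,1]$, let $\Phi_\mu$ solve
\[
\partial_t\Phi_\mu+\frac{\xi''(t)}2\Big(\partial_{xx}\Phi_\mu+\mu([0,t])(\partial_x\Phi_\mu)^2\Big)=0,
\qquad \Phi_\mu(1,x)=\log\cosh x .
\]
The Parisi formula \cite{Gue03,Tal06a,Pan14} states that
\begin{equation}\label{eq:parisi}
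\lim_{N\to\infty}\frac1N\E\log\sum_\sigma e^{H_N(\sigma)}
=\min_\mu\Big\{\log2+\Phi_\mu(0,h)-\frac12\int_0^1t\xi''(t)\mu([0,t])\,\de t\Big\}.
\end{equation}
The minimizer is unique \cite{AC15b} and is called the Parisi measure.

Phases are named after the support of this measure. One point means replica symmetry, $k+1$ points mean $k$-step replica symmetry breaking, and an interval means full replica symmetry breaking. Points and intervals can also be combined. Determining which measures actually occur is a long-standing problem (see \cite{Tal06b,AC15a}), and the terminology rests on positive answers to two questions:
\begin{enumerate}
\item \emph{Does the support have finitely many connected components, or can it contain an infinite sequence of isolated atoms, or a Cantor set?}
\item \emph{Does a typical model lie inside a phase, meaning that all nearby models have the same pattern of points and intervals?}
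\end{enumerate}
For spherical spins the variational problem is explicit, and the first question was answered by Jagannath and Tobasco \cite{JT18}. For Ising spins, to our knowledge, both questions have remained open outside particular models and temperature ranges.

We answer both for almost every mixture. A random mixture is \textbf{generic} if its coefficients are independent and there is a set $S\subseteq\{2,3,\dots\}$ with $\sum_{p\in S}1/p=\infty$ such that $\gamma_p$ has a density for each $p\in S$. The other coefficients may be deterministic. For example, any mixture becomes generic after adding an independent uniform variable on $[0,\eps4^{-p}]$ to each $\gamma_p$. Our method comes from Polyanskiy and Sellke \cite{PS25}. They proved that the optimality conditions of the Gaussian mixture NPMLE are almost surely strict, because a degenerate optimizer would have to solve more equations than it has parameters.

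We first recall the optimality conditions for \eqref{eq:parisi}. Let $\mu$ be the Parisi measure, and let $Y_0=h$ and $\de Y_t=\xi''(t)\mu([0,t])\partial_x\Phi_\mu(t,Y_t)\de t+\sqrt{\xi''(t)}\,\de B_t$. Define
\[
\cG(t)=\int_t^1\xi''(s)\Big(\E\big[\partial_x\Phi_\mu(s,Y_s)^2\big]-s\Big)\de s,
\qquad
\lambda(t)=1-\xi''(t)\E\big[\partial_{xx}\Phi_\mu(t,Y_t)^2\big].
\]

\begin{proposition}[\cite{JT17}]\label{prop:kkt}
The Parisi measure satisfies $\supp(\mu)\subseteq\argmin_{[0,1]}\cG$, and $\lambda\ge0$ on $\supp(\mu)$.
\end{proposition}

The quantity $\lambda$ is the \emph{replicon}, and $\lambda\geq0$ is the stability condition of de Almeida and Thouless \cite{AT78}.

\subsection{Structural Results}

\begin{definition}
The Parisi measure $\mu$ is \textbf{regular} if its support has finitely many connected components and, for each component $[a,a']$ with $a<a'$, the restriction of $\mu$ to $(a,a')$ has a density in $C^\infty([a,a'])$. Its \emph{type} is then the ordered list of components, each recorded as a point or an interval.
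\end{definition}

\begin{theorem}\label{thm:finite}
Let $\xi$ be generic. Almost surely, the Parisi measure of $(\beta^2\xi,\beta h)$ is regular for all $\beta>0$ and all $h\in\R$ simultaneously.
\end{theorem}

Our second result shows that the inclusion in Proposition~\ref{prop:kkt} is typically an equality, and that the remaining inequalities are strict wherever they can be.

\begin{theorem}\label{thm:strict}
Let $\xi$ be generic and fix $h\in\R$. If $h=0$, assume also that $2,3,4\in S$. Almost surely there is a closed countable set $\mathcal B\subseteq(0,\infty)$ such that for every $\beta\notin\mathcal B$, the Parisi measure $\mu$ of $(\beta^2\xi,\beta h)$ is regular and:
\begin{enumerate}[label=(\Roman*)]
\item\label{it:I} $\supp(\mu)=\argmin\cG$.
\item\label{it:II} $\lambda(t)>0$ at every isolated point $t$ of $\supp(\mu)$.
\item\label{it:III} On each interval component, the density of $\mu$ is strictly positive, including at the endpoints.
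\end{enumerate}
Each deterministic $\beta>0$ almost surely lies outside $\mathcal B$.
\end{theorem}

We call a model \textbf{non-degenerate} if its Parisi measure is regular and satisfies \ref{it:I}--\ref{it:III}. Non-degeneracy has the following deterministic consequences.

\begin{theorem}\label{thm:phases}
Suppose $(\xi,h)$ is non-degenerate. Then:
\begin{enumerate}[label=(\Alph*)]
\item\label{it:A} The Parisi measure has an atom at every non-zero endpoint of an interval component. In particular the largest point of its support is an atom.
\item\label{it:B} All models in a neighborhood of $(\xi,h)$ are non-degenerate, and their Parisi measures have the same type.
\end{enumerate}
\end{theorem}

Combining the last two theorems answers the second question.

\begin{corollary}
For each $h$, the mixtures $\xi$ for which $(\xi,h)$ is non-degenerate form an open dense set, on which the type is locally constant. In the setting of Theorem~\ref{thm:strict}, the type is constant on each component of $(0,\infty)\setminus\mathcal B$.
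\end{corollary}

These results do not decide regularity for a prescribed mixture. They also do not treat zero temperature or $\gamma_2=0$. For a prescribed mixture, Proposition~\ref{prop:contact} shows that regularity can fail only if infinitely many explicit equations hold at a single point. Remark~\ref{rem:degree} gives a version of Theorem~\ref{thm:finite} for polynomial mixtures.

\subsection{Counting Equations for an Infinite-Dimensional Unknown}

In \cite{PS25} the optimizer has $k$ atoms, so it ranges over a space of dimension $2k-1$. A degeneracy adds one equation, and a union bound over a net of that space shows it has probability zero. No such net is available here. The Parisi measure may have a continuous part, and finiteness of its description is what we want to prove. One also cannot count zeros by analyticity, since $\cG$ is not analytic across an atom.

Instead we count equations locally. Degeneracy at a point $t$ forces several of the derivatives $\xi''(t),\xi'''(t),\dots$ to equal quantities computed from $\mu$ (Section~\ref{sec:contact}). These quantities are Lipschitz in three numbers attached to $t$ and in a weak norm of $\mu$. That norm is in turn controlled by, essentially, the $L^2$ norm of $\xi''$ (Section~\ref{sec:lip}). Now a polynomial can have prescribed derivatives at $t$ while its second derivative is tiny in $L^2$. Against such a perturbation the Parisi measure has at most three parameters with which to respond. So four equations are enough to make a degeneracy exceptional (Section~\ref{sec:main}), and having infinitely many components imposes infinitely many.

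\subsection{Other Related Work}

The structure of Ising Parisi measures was studied by Talagrand \cite{Tal06b} and by Auffinger and Chen \cite{AC15a}. The latter work proves smoothness on any interval contained in the support, so Lemma~\ref{lem:gap}(a) below is essentially theirs. It also gives sufficient conditions for an atom at the top of the support. Much sharper information is available for particular models, above all the Sherrington--Kirkpatrick model \cite{ACZ20,Zho25}. Those results complement ours, which do not identify the type.

Our proof of strong convexity is a quantitative form of the stochastic control argument of \cite{AC15b,JT16}. The use of a fourth derivative to detect gaps in the support follows the spherical rule of signs in \cite{JT18}.

Generic regularity is known for equilibrium measures in an analytic external field \cite{KM00}, and for the obstacle problem in low dimensions \cite{FRS20}. Proving that a set is null by slicing it with finite-dimensional subspaces is the method of prevalence \cite{HSY92}. Recent work on the supports of other optimal measures includes \cite{Wan26,HSW26} for the multivariate NPMLE and \cite{BD26,FZGW26} for the peak-limited Gaussian channel. In those problems the analog of $\cG$ is analytic.

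\subsection{Notation and Change of Time}

Let $J_0$ consist of the six smallest elements of $S$, and put $d=1+\max J_0\ge8$. (In deterministic statements take $d=8$.) For $K>1$, let $\cM_K$ be the set of pairs $(\xi,h)$ with $\xi\in C^\infty([0,1])$ and
\[
\xi(0)=\xi'(0)=0,\qquad \min\xi''>1/K,\qquad \max_{j\le d}\|\xi^{(j)}\|_\infty<K,\qquad |h|<K .
\]
We do not require $\xi$ to be a mixture here. Constants $c,C>0$ are uniform over $\cM_K$ unless we say otherwise. We extend $\xi$ to $[0,\infty)$ by setting $\xi''(t)=\xi''(1)$ for $t\geq1$, and measure perturbations in the norm
\[
\|e\|=\|e''\|_{L^2[0,1]}+|e''(1)| .
\]
We use $\tau=\xi'(t)$ as the time variable, with horizon $T=K$, and let $q:[0,T]\to[0,\infty)$ be the inverse of $\xi'$. Since $q'=1/\xi''(q)$ and $\xi''$ is Lipschitz, any two models in $\cM_K$ satisfy
\begin{equation}\label{eq:q}
\|\wt q-q\|_\infty+\|\wt q\,'-q'\|_{L^2}\le C\|\wt\xi-\xi\| .
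\end{equation}

Let $\alpha$ be the distribution function of a probability measure $\de\alpha$ on $[0,T]$. Define $\Phi$ and $X$ by
\begin{align*}
&\partial_\tau\Phi+\tfrac12\big(\partial_{xx}\Phi+\alpha(\partial_x\Phi)^2\big)=0, &&\Phi(T,x)=\log\cosh x,\\
&\de X_\tau=\alpha(\tau)\partial_x\Phi(\tau,X_\tau)\de\tau+\de B_\tau, &&X_0=h .
\end{align*}
These objects do not involve $\xi$. Put $u_k=\partial_x^k\Phi$ and $U_k(\tau)=u_k(\tau,X_\tau)$. For a polynomial $F$ in variables $z_1,z_2,\dots$, write $\av F_\tau=\E F(U_1(\tau),U_2(\tau),\dots)$. Finally set
\[
\Gamma(\tau)=\av{z_1^2}_\tau,\qquad W=\Gamma-q,\qquad G(\tau)=\int_\tau^TW-\min_{s\in[0,T]}\int_s^TW\ \ge0 .
\]
We say $\alpha$ is \emph{stationary} for $(\xi,h)$ if $G=0$ on $\supp(\de\alpha)$.

For a mixture, let $\de\alpha$ be the image of the Parisi measure under $\xi'$. On $[\xi'(1),T]$ we then have $\alpha=1$, $\Phi=\log\cosh x+(T-\tau)/2$, and $\Gamma<1\le q$. Hence the choice of horizon is immaterial, and for $t\in[0,1]$,
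\[
G(\xi'(t))=\cG(t)-\min\cG,\qquad \lambda(t)=-\xi''(t)W'(\xi'(t)).
\]
By Proposition~\ref{prop:kkt}, $\alpha$ is stationary. All zeros of $G$ lie in $[0,\xi'(1))$, and $W=-G'$ vanishes at each of them. At $\tau=0$ this follows from $W(0)=u_1(0,h)^2\ge0$, which also shows that $G(0)=0$ is possible only if $h=0$.

\subsection{Preliminary Smoothness Estimates}

We use the following known facts \cite{AC15a,AC15b,JT16}. For $k\geq1$, the function $u_k$ is bounded and Lipschitz, uniformly in $\alpha$. Also $u_1$ is odd in $x$, $|u_1|<1$ and $0<u_2\le1$. Moreover
\begin{equation}\label{eq:control}
\Phi(0,h)=\max_v\ \E\Big[\log\cosh\Big(h+\int_0^T\alpha v\,\de\tau+B_T\Big)-\frac12\int_0^T\alpha v^2\,\de\tau\Big],
\end{equation}
where $v$ ranges over progressively measurable processes with $|v|\le1$, and $v=U_1$ attains the maximum.

Differentiating the PDE and applying It\^o's formula gives
\[
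\de U_k=-\frac\alpha2\sum_{i=1}^{k-1}\binom kiU_{i+1}U_{k-i+1}\,\de\tau+U_{k+1}\,\de B .
\]
Thus $U_1$ is a martingale and $U_2$ is a supermartingale with final value $\sech^2X_T$. The drift of $X$ is at most $1$ in absolute value, so
\begin{equation}\label{eq:lower}
\av{z_2^2}_\tau\geq c,\qquad\av{z_2^3}_\tau\ge c,\qquad c|h|\le|u_1(0,h)|\le|h| .
\end{equation}
It\^o's formula also gives linear operators $D_0,D_1$ on polynomials, independent of the model, such that
\begin{equation}\label{eq:ito}
\frac{\de}{\de\tau}\av F_\tau=\av{D_0F}_\tau+\alpha(\tau)\av{D_1F}_\tau\quad\text{a.e.}
\end{equation}
In particular each $\av F_\tau$ is Lipschitz in $\tau$. The first values are
\[
D_0z_1^2=z_2^2,\qquad D_1z_1^2=0,\qquad D_0z_2^2=z_3^2,\qquad D_1z_2^2=-2z_2^3 .
\]

When comparing $(\alpha,h)$ with $(\wt\alpha,\wt h)$, we always write
\[
b=\wt\alpha-\alpha,\qquad A(\tau)=\int_\tau^Tb,\qquad \Delta=\|A\|_{L^2}+(|h|+|\wt h|)\,|A(0)| .
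\]
The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:moments}
For every polynomial $F$ there is $C_F$ such that for all $\alpha,\wt\alpha$, all $|h|,|\wt h|<K$ and all $\tau$,
\[
\big|\av F_\tau^{\wt\alpha,\wt h}-\av F_\tau^{\alpha,h}\big|\le C_F\big(|A(\tau)|+\Delta+|\wt h-h|\big).
\]
\end{lemma}

\section{Degeneracy Forces High-Order Contact}\label{sec:contact}

In this section the model is fixed, $\alpha$ comes from its Parisi measure, and constants may depend on the model. For $0\le\tau<\xi'(1)$, $m\in\R$ and $j\ge0$, define
\[
\Gamma_j(\tau,m)=\av{(D_0+mD_1)^jz_1^2}_\tau,\qquad w_j(\tau,m)=\Gamma_j(\tau,m)-q^{(j)}(\tau).
\]
By \eqref{eq:ito}, for $m\in[0,1]$ we have
\begin{equation}\label{eq:ladder}
\partial_\tau w_j(\tau,m)=w_{j+1}(\tau,m)+O(|\alpha(\tau)-m|).
\end{equation}
In particular $W^{(j)}=w_j(\cdot,m)$ on any open interval where $\alpha\equiv m$. Put
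\[
\kappa(\tau)=2\av{z_2^3}_\tau>0,\qquad f(\tau)=\frac{\av{z_3^2}_\tau-q''(\tau)}{\kappa(\tau)},\qquad \rho(\tau)=\frac{w_3(\tau,f(\tau))}{\kappa(\tau)} .
\]
Then $W$ is $C^1$ with locally Lipschitz derivative, and
\begin{equation}\label{eq:w2}
w_1=W',\qquad w_2(\tau,m)=\kappa(\tau)(f(\tau)-m),\qquad W''=\kappa\,(f-\alpha)\ \text{ a.e.}
\end{equation}
Integrating \eqref{eq:ladder} repeatedly gives, for $j\le k$ and $s\to0$,
\begin{equation}\label{eq:taylor}
w_j(\tau_0+s,m)=\sum_{i=j}^kw_i(\tau_0,m)\frac{s^{i-j}}{(i-j)!}+O\big(|s|^{k-j+1}+|s|\sup|\alpha-m|\big),
\end{equation}
where the supremum is over the open interval between $\tau_0$ and $\tau_0+s$.

\begin{lemma}\label{lem:gap}
Let $\tau_-<\tau_+$ be zeros of $G$.
\begin{enumerate}[label=(\alph*)]
\item If $G\equiv0$ on $[\tau_-,\tau_+]$, then $\alpha=f$ on $(\tau_-,\tau_+)$. Moreover $f\in C^\infty([\tau_-,\tau_+])$ and $f'=\rho$ there.
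\item If $\alpha$ is constant on $(\tau_-,\tau_+)$, then some $r\in(\tau_-,\tau_+)$ satisfies $w_2(r,\alpha(r))=0$ and $w_3(r,\alpha(r))\le0$. In particular $\rho(r)\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) we have $W\equiv0$, so $\alpha=f$ by \eqref{eq:w2} and right continuity. If every $\av F$ is $C^k$ on $[\tau_-,\tau_+]$ then so is $f$, and \eqref{eq:ito} shows that every $\av F$ is $C^{k+1}$. This proves smoothness. Differentiating $w_2(\tau,m)=\kappa(f-m)$ in $\tau$ and then setting $m=f(\tau)$ gives $w_3(\tau,f(\tau))=\kappa f'$.

In (b), $W$ is smooth on $(\tau_-,\tau_+)$ and vanishes at both ends. If $W\equiv0$ then any $r$ works. Otherwise $G$ has a positive maximum inside, so there are $\tau_-<x<y<\tau_+$ with $W(x)<0<W(y)$. By the mean value theorem, $W'$ takes a negative, a positive and a negative value, in that order. So $W'$ has an interior local maximum $r$, where $W''(r)=0$ and $W'''(r)\le0$.
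\end{proof}

By part (a), the Parisi measure is regular as soon as its support has finitely many components.

\begin{definition}
A pair $(t,m)\in[0,1)\times[0,1]$ is a \textbf{contact of order $k$} if $w_j(\xi'(t),m)=0$ for $1\le j\le k$.
\end{definition}

\begin{proposition}\label{prop:contact}
Let $\mu$ be the Parisi measure.
\begin{enumerate}[label=(\alph*)]
\item If $\supp(\mu)$ has infinitely many components, then some $(t,m)$ with $t\in\supp(\mu)$ is a contact of every order.
\item Suppose the density of $\mu$ vanishes at a point $t$ of an interval component. Then $(t,f(\xi'(t)))$ is a contact of order $3$. If $t$ is interior to the component, it is a contact of order $4$.
\item If $t\in\supp(\mu)$ and $\lambda(t)=0$, then $(t,0)$ is a contact of order $1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The support of $\de\alpha$ has infinitely many gaps with both endpoints in the support. Choose a sequence of distinct gaps converging to a point $\tau_0$ from one side, and let $m$ be the limit of $\alpha$ at $\tau_0$ from that side. Zeros of $W$ accumulate at $\tau_0$, so $w_1(\tau_0,m)=0$.

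Let $r$ be the point given by Lemma~\ref{lem:gap}(b) in one of these gaps, and put $s=r-\tau_0$ and $a=\alpha(r)-m$. Along the sequence, $s\to0$ and $a\to0$. Since $\alpha$ is monotone, $as\ge0$, and $|\alpha-m|\le|a|$ between $\tau_0$ and $r$. The equation $w_2(r,\alpha(r))=0$ reads
\[
w_2(r,m)=\kappa(r)\,a ,
\]
and passing to the limit gives $w_2(\tau_0,m)=0$.

Suppose $k\ge3$ is the first index for which $\omega=w_k(\tau_0,m)\neq0$. By \eqref{eq:taylor} with $j=2$,
\[
\big(\kappa(r)+O(|s|)\big)\,a=\frac{\omega s^{k-2}}{(k-2)!}\big(1+O(|s|)\big).
\]
For small $s$ it follows that $a=O(|s|^{k-2})$ and that $a$ has the sign of $\omega s^{k-2}$. Since $as\geq0$, we get $\omega s^{k-3}>0$. Now \eqref{eq:taylor} with $j=3$ yields
\[
w_3(r,\alpha(r))=w_3(r,m)+O(|a|)=\frac{\omega s^{k-3}}{(k-3)!}+O(|s|^{k-2})>0 .
\]
This contradicts the choice of $r$.

(b) Let $\tau_0=\xi'(t)$ and $m=f(\tau_0)$. On the component $W\equiv0$, so $w_1(\tau_0,m)=0$. Inside the component we have $\alpha(\tau_0+s)-m=O(|s|^n)$ with $n=2$. If $t$ is interior we may take $n=3$, because the density is smooth and non-negative. Hence $w_2(\tau_0+s,m)=\kappa\cdot(\alpha-m)=O(|s|^n)$. Comparing with \eqref{eq:taylor} for $j=2$ and $k=n+1$ shows that $w_2,\dots,w_{n+1}$ vanish at $(\tau_0,m)$.

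(c) This holds because $\lambda=-\xi''w_1$ and $w_1$ does not depend on $m$.
\end{proof}

\section{Lipschitz Dependence of the Parisi Measure}\label{sec:lip}

We first show that $\alpha\mapsto\Phi(0,h)$ is strongly convex in a weak norm.

\begin{lemma}\label{lem:convex}
For all $\alpha,\wt\alpha$ and $|h|<K$,
\[
\wt\Phi(0,h)-\Phi(0,h)-\frac12\int_0^Tb\,\Gamma^{\alpha,h}\,\de\tau\ \ge\ c\,\big(\|A\|_{L^2}^2+h^2A(0)^2\big).
\]
\end{lemma}

\begin{proof}
Let $X$ and $U_k$ be the processes for $(\alpha,h)$, and put $M=\int_0^TbU_1\,\de\tau$. Then $|M|\le T$. The control $U_1$ is optimal in \eqref{eq:control} for $\alpha$ and admissible for $\wt\alpha$, so
\[
\wt\Phi(0,h)-\Phi(0,h)\ge\E\big[\log\cosh(X_T+M)-\log\cosh X_T\big]-\frac12\int_0^Tb\,\Gamma .
\]
By Taylor's theorem the bracket is at least $M\tanh X_T+\frac12ZM^2$, where $Z=\sech^2(|X_T|+T)$. Since $U_1$ is a martingale with final value $\tanh X_T$, we have $\E[M\tanh X_T]=\int b\,\Gamma$. It remains to show that $\E[ZM^2]\ge c\nu^2$, where $\nu^2=\|A\|_{L^2}^2+h^2A(0)^2$.

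Integration by parts gives
\[
M=A(0)u_1(0,h)+\int_0^TAU_2\,\de B .
\]
Hence $\E M^2\ge c\nu^2$ by \eqref{eq:lower}, and $\E M^4\le C\nu^4$ by the Burkholder--Davis--Gundy inequality. Also $\E Z^{-2}\le C$, because $|X_T|\le K+T+|B_T|$. H\"older's inequality
\[
\E M^2\le(\E ZM^2)^{1/2}(\E M^4)^{1/4}(\E Z^{-2})^{1/4}
\]
now completes the proof.
\end{proof}

\begin{proposition}\label{prop:lip}
If $\alpha,\wt\alpha$ are stationary for $(\xi,h),(\wt\xi,\wt h)\in\cM_K$, then
\[
\Delta+\|\wt G-G\|_\infty\le C\big(\|\wt\xi-\xi\|+|\wt h-h|\big).
\]
\end{proposition}

\begin{proof}
Assume $|h|\ge|\wt h|$. Apply Lemma~\ref{lem:convex} with field $h$ twice, exchanging $\alpha$ and $\wt\alpha$, and add. This gives
\[
c\Delta^2\le\int_0^Tb\,\big(\Gamma^{\wt\alpha,h}-\Gamma^{\alpha,h}\big).
\]
By Fubini's theorem and stationarity, $\int bW=\int G\,\de\wt\alpha\ge0$ and $\int b\wt W=-\int\wt G\,\de\alpha\le0$. With $g=\Gamma^{\wt\alpha,h}-\Gamma^{\wt\alpha,\wt h}+\wt q-q$, it follows that
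\[
c\Delta^2\le\int_0^Tbg=A(0)g(0)+\int_0^TAg' .
\]
Here $|g(0)|=|\wt u_1(0,h)^2-\wt u_1(0,\wt h)^2|\le(|h|+|\wt h|)|\wt h-h|$. Since $\Gamma'=\av{z_2^2}$, Lemma~\ref{lem:moments} with equal distribution functions and \eqref{eq:q} give $\|g'\|_{L^2}\le C(\|\wt\xi-\xi\|+|\wt h-h|)$. This proves the bound on $\Delta$. Finally $\|\wt G-G\|_\infty\le2\|\wt W-W\|_{L^1}$, which is bounded using Lemma~\ref{lem:moments} and \eqref{eq:q}.
\end{proof}

The function $A$ is $1$-Lipschitz, so it tends to zero uniformly when $\Delta\to0$. Thus the Parisi measure is weakly continuous in $(\xi,h)$, and $G$ and every $\av F$ depend continuously on $(\xi,h)$ in the uniform norm. In particular the sets of tuples considered in the next section are Borel.

\begin{corollary}\label{cor:jets}
Let $k\le d-2$, and let $(t,m),(\wt t,\wt m)$ be contacts of order $k$ for two models in $\cM_K$. Put $\tau=\xi'(t)$ and $\wt\tau=\wt\xi'(\wt t)$. Then for $2\le i\le k+1$,
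\[
\big|(\wt\xi-\xi)^{(i)}(\wt t)\big|\le C\Big(|\wt\tau-\tau|+|\wt m-m|+|A(\tau)|+\|\wt\xi-\xi\|+|\wt h-h|\Big).
\]
\end{corollary}

\begin{proof}
At a contact, $q^{(j)}(\tau)=\Gamma_j(\tau,m)$ for $1\le j\le k$. Since $\xi'$ is the inverse of $q$, we can write $\xi^{(i)}(t)$ as a universal polynomial in $\Gamma_1,\dots,\Gamma_k$ and $1/\Gamma_1$, evaluated at $(\tau,m)$. The $\Gamma_j$ are bounded and Lipschitz in $(\tau,m)$, and $\Gamma_1\ge c$ by \eqref{eq:lower}. So Lemma~\ref{lem:moments} and Proposition~\ref{prop:lip} bound $|\wt\xi^{(i)}(\wt t)-\xi^{(i)}(t)|$ as claimed. It remains to note that $|\xi^{(i)}(\wt t)-\xi^{(i)}(t)|\le K|\wt t-t|$, and that $|\wt t-t|\le C(|\wt\tau-\tau|+\|\wt\xi-\xi\|)$ by \eqref{eq:q}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:finite} and \ref{thm:strict}}\label{sec:main}

\subsection{M\"untz Polynomials and Dimension Counting}

Let $V_S$ be the linear span of $\{t^p:p\in S\}$. M\"untz's theorem states that if positive integers $n_i$ are distinct and $\sum1/n_i=\infty$, then the span of the $t^{n_i}$ is dense in $\{g\in C[0,1]:g(0)=0\}$. Apply this to $n$-th derivatives and integrate $n$ times. We find that every smooth function on $[0,1]$ vanishing near $0$ is a $C^n$ limit of elements of $V_S$, for every $n$.

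\begin{lemma}\label{lem:muntz}
Let $J\subseteq\{2,3,\dots\}$ be finite, $t_*\in[0,1)$ and $\eps>0$. If $t_*=0$, assume $J\subseteq S$. There are $e_j\in V_S$ for $j\in J$, and a neighborhood $I$ of $t_*$ in $[0,1)$, such that
\[
\|e_j\|<\eps,\qquad |e_j^{(i)}(t)-1_{i=j}|<\eps\qquad\text{for all }i,j\in J,\ t\in I .
\]
\end{lemma}

\begin{proof}
Let $\chi$ be smooth and compactly supported, with $\chi=1$ near $0$. Put $g_j(t)=\chi((t-t_*)/\ell)\,(t-t_*)^j/j!$. Then $g_j^{(i)}(t_*)=1_{i=j}$, and $\|g_j\|=O(\ell^{j-3/2})$ as $\ell\to0$. If $t_*>0$ and $\ell$ is small, then $g_j$ vanishes near $0$. If $t_*=0$, then $g_j-t^j/j!$ does. In both cases $g_j$ is a $C^{\max J}$ limit of elements of $V_S$. Continuity provides $I$.
\end{proof}

The next lemma takes the place of the union bound in \cite{PS25}. A \emph{tuple} consists of a mixture followed by finitely many real numbers.

\begin{lemma}\label{lem:count}
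Let $B$ be a Borel set of tuples, let $\Psi:B\to\R^n$ be bounded and Borel, and let $e_1,\dots,e_r\in V_S$ be linearly independent. Suppose that any two tuples in $B$ whose mixtures differ by $\sum_j\theta_je_j$ satisfy
\begin{equation}\label{eq:graph}
|\theta|\le C|\wt\Psi-\Psi| .
\end{equation}
Then the following hold almost surely for generic $\xi$. If $n<r$, no tuple of $B$ begins with $\xi$. If $n=r$, then $\Psi$ takes finitely many values on the tuples of $B$ that begin with $\xi$.
\end{lemma}

\begin{proof}
Restrict to mixtures of the form $\xi_0+\sum_j\theta_je_j$, with $\xi_0$ fixed. By \eqref{eq:graph}, $\theta$ is a Lipschitz function of $\Psi$. Extend it to a Lipschitz map from a ball in $\R^n$ to $\R^r$. If $n<r$, its image is Lebesgue null. If $n=r$, the area formula shows that almost every point has finitely many preimages. So in both cases the exceptional set of mixtures meets each such slice in a null set.

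The exceptional set is a projection of a Borel set (of tuples, or of sequences of tuples), so it is universally measurable. The $e_j$ involve only finitely many coefficients, which have a joint density. Condition on the others and apply Fubini's theorem.
\end{proof}

When applying the lemma, we may omit coordinates of $\Psi$ that are constant on $B$.

\begin{proposition}\label{prop:count}
Fix $K>1$, $k\le d-2$ and a non-empty $J\subseteq\{2,\dots,k+1\}$. Let $B$ be a Borel set of tuples $(\xi,\beta,h,t,m)$ such that $\beta\in[1/K,K]$, $(\beta^2\xi,\beta h)\in\cM_K$, and $(t,m)$ is a contact of order $k$ for this model. If $J\not\subseteq S$, assume $t>0$ on $B$. Write $\tau=\beta^2\xi'(t)$. Suppose a bounded Borel map $\Xi$ on $B$ and a constant $L$ satisfy
\begin{equation}\label{eq:free}
|\wt\tau-\tau|+|\wt m-m|+|A(\tau)|\le L\big(|\wt\Xi-\Xi|+\Delta\big)
\end{equation}
for any two tuples in $B$. Then $B$ is a countable union of sets to which Lemma~\ref{lem:count} applies, with $r=|J|$ and $\Psi=(\beta,h,\Xi)$.
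\end{proposition}

\begin{proof}
Apply Corollary~\ref{cor:jets} to the two models, and use \eqref{eq:free} and Proposition~\ref{prop:lip}. We obtain $C_1$, depending only on $K,d,L$, such that any two tuples in $B$ satisfy
\begin{equation}\label{eq:key}
\max_{i\in J}\big|(\wt\xi-\xi)^{(i)}(\wt t)\big|\le C_1\big(|\wt\Psi-\Psi|+\|\wt\xi-\xi\|\big).
\end{equation}
Choose $\eps=1/(2r(1+C_1))$. Countably many of the neighborhoods $I$ from Lemma~\ref{lem:muntz} cover all values of $t$ occurring in $B$. Fix one, with its polynomials $e_j$, and restrict to tuples with $t\in I$. The $e_j$ are linearly independent because $r\eps<1$. If $\wt\xi-\xi=\sum_j\theta_je_j$, then \eqref{eq:key} gives
\[
(1-r\eps)|\theta|_\infty\le C_1|\wt\Psi-\Psi|+C_1r\eps|\theta|_\infty .
\]
Thus $|\theta|_\infty\le2C_1|\wt\Psi-\Psi|$, which is \eqref{eq:graph}.
\end{proof}

The coordinates of $\Xi$ are the free parameters, and $|J|$ is the number of equations. Three free parameters always suffice. Indeed
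\begin{equation}\label{eq:three}
\Xi=\Big(\tau,\ m,\ \int_\tau^T\alpha\Big)
\end{equation}
satisfies \eqref{eq:free}, because $|A(\tau)|\le\big|\int_{\wt\tau}^T\wt\alpha-\int_\tau^T\alpha\big|+|\wt\tau-\tau|$.

\subsection{Finiteness of the Number of Components}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Fix an integer $K$. Apply Proposition~\ref{prop:count} with $k=d-2$, $J=J_0$ and $\Xi$ as in \eqref{eq:three}, taking for $B$ the set of all tuples allowed there. The map $\Psi$ has five coordinates and $|J_0|=6$. By Lemma~\ref{lem:count}, almost surely no tuple in $B$ begins with $\xi$. Taking a union over $K$, almost surely no model $(\beta^2\xi,\beta h)$ has a contact of order $d-2$. Proposition~\ref{prop:contact}(a) and Lemma~\ref{lem:gap}(a) complete the proof.
\end{proof}

\begin{remark}\label{rem:degree}
Take $S=\{2,3,\dots\}$. On the support, $t=\Gamma(\tau)\le\E\tanh^2X_T\le1-c$. So for fixed $K$, finitely many neighborhoods $I$ suffice in this proof, and the polynomials used have degree at most some $D(K)$. Consequently, for every $D\ge D(K)$ and Lebesgue-almost every mixture $\xi$ of degree $D$, all models $(\beta^2\xi,\beta h)\in\cM_K$ with $\beta\in[1/K,K]$ have regular Parisi measures.
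\end{remark}

\subsection{Generic Behavior of the Density and of $\cG$}

Now $h$ is fixed, and we work on the event of Theorem~\ref{thm:finite}. Let $\mathcal B$ be the set of $\beta$ at which the model is degenerate. It is closed by Theorem~\ref{thm:phases}\ref{it:B}, which is proved independently in Section~\ref{sec:phases}.

We will cover the failures of \ref{it:I}--\ref{it:III} by countably many sets to which Lemma~\ref{lem:count} applies, with $\Psi=(\beta,\Xi)$ and with $\Xi$ having $r-1$ coordinates. The case $n=r$ of that lemma then shows that $\mathcal B$ is countable. Fixing $\beta$ as well puts us in the case $n<r$, which gives the last assertion of Theorem~\ref{thm:strict}. Throughout, $K$ ranges over the integers, $\beta\in[1/K,K]$, and $(\beta^2\xi,\beta h)\in\cM_K$.

\begin{proof}[Proof of Theorem~\ref{thm:strict}, parts \ref{it:II} and \ref{it:III}]
By Proposition~\ref{prop:contact}, each failure produces a contact $(t,m)$. There are four cases.
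\begin{center}
\begin{tabular}{lccc}
Degeneracy & $k$ & $J$ & $\Xi$\\ \hline
density vanishes at an interior point & $4$ & $\{2,3,4,5\}$ & $(\tau,m,\int_\tau^T\alpha)$\\
density vanishes at the endpoint $t=0$ & $3$ & $\{2,3,4\}$ & $(m,\int_0^T\alpha)$\\
density vanishes at an endpoint $t>0$ & $3$ & $\{2,3,4\}$ & $(\tau,m)$\\
$\lambda=0$ at an isolated atom & $1$ & $\{2\}$ & none
\end{tabular}
\end{center}
In each row $\Xi$ has $|J|-1$ coordinates. The point $t=0$ can lie in the support only if $h=0$, and then $\{2,3,4\}\subseteq S$ by assumption. So by Proposition~\ref{prop:count} it suffices to verify \eqref{eq:free}, after splitting each case into countably many pieces. For the first two rows this is \eqref{eq:three}.

For the other two rows we use the following fact. If $A$ is affine on an interval of length at least $\eta/2$, then
\begin{equation}\label{eq:affine}
|A|+|b|\le C_\eta\Delta\quad\text{on that interval}.
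\end{equation}
This holds because all norms on affine functions are equivalent.

In the third row, $\alpha$ is constant on $(\tau,\tau+\eta)$ or on $(\tau-\eta,\tau)$ for some rational $\eta>0$. Fix $\eta$ and the side, and restrict $\tau$ to an interval of length less than $\eta/2$. For any two such tuples, $A$ is affine on an interval of length at least $\eta/2$ with $\tau$ or $\wt\tau$ as an endpoint. Hence $|A(\tau)|\le C_\eta\Delta+|\wt\tau-\tau|$, which gives \eqref{eq:free}.

In the fourth row $m=0$. If $\tau=0$, the argument just given shows $|A(0)|\le C_\eta\Delta$. If $\tau>0$, fix a rational $\eta$ such that the atom has mass $p\ge\eta$ and is the only point of the support in $(\tau-\eta,\tau+\eta)\subseteq[0,T]$. Again restrict $\tau$ to an interval of length less than $\eta/2$. Consider two such tuples, with $\tau\le\wt\tau$. Then $b$ equals a constant $b_-$ on $(\wt\tau-\eta,\tau)$, and is also constant on $(\wt\tau,\tau+\eta)$. By \eqref{eq:affine},
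\[
|b_-|+|A(\tau)|+|A(\wt\tau)|\le C_\eta\Delta .
\]
On $(\tau,\wt\tau)$ we have $b=b_--p$. Therefore
\[
\eta(\wt\tau-\tau)\le p(\wt\tau-\tau)=b_-(\wt\tau-\tau)+A(\wt\tau)-A(\tau)\le C_\eta'\Delta ,
\]
and \eqref{eq:free} holds with no free parameters.
\end{proof}

For part \ref{it:I} we use a different perturbation. It raises $G$ away from the support without moving the Parisi measure.

\begin{proof}[Proof of Theorem~\ref{thm:strict}, part \ref{it:I}]
Let $I\subseteq[0,1)$ be a closed interval with rational endpoints, and let $I^\eta$ be its open $\eta$-neighborhood, where $\eta$ is rational and $1\notin I^\eta$. Let $B$ consist of the pairs $(\xi,\beta)$ for which $\cG$ attains its minimum in $I$ while $\supp(\mu)\cap I^\eta=\emptyset$. Every failure of \ref{it:I} lies in one of these countably many sets.

Choose a smooth $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $I^{\eta/3}$, vanishes outside $I^{2\eta/3}$, and is constant near $0$. Put $g=\chi(0)-\chi$. For a small $\eps$ chosen below, take a non-zero $e\in V_S$ with $\|e-g\|\le\eps$. We claim there is $\theta_0\in(0,1)$ such that
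\begin{equation}\label{eq:claim}
(\xi,\beta)\in B,\quad(\xi+\theta e,\wt\beta)\in B,\quad 0<\theta<\theta_0
\qquad\Longrightarrow\qquad\theta\le C|\wt\beta-\beta| .
\end{equation}
Split $B$ into countably many pieces according to the value of a coefficient that appears in $e$. Then \eqref{eq:claim} gives \eqref{eq:graph} on each piece, with $r=1$ and $\Psi=\beta$, as required.

To prove the claim, let $\alpha,q,G$ belong to $(\beta^2\xi,\beta h)$, and consider $\zeta=\beta^2(\xi+\theta g)$. For small $\theta_0$ we have $(\zeta,\beta h)\in\cM_{2K}$. Up to an additive constant, $G(\tau)=Q(\tau)-\int_0^\tau\Gamma$, where
\[
Q(\tau)=\int_0^\tau q=\max_{t\ge0}\big(\tau t-\beta^2\xi(t)\big).
\]
If we replace $\beta^2\xi$ by $\zeta$ and keep $\alpha$, then $\Gamma$ is unchanged. Up to a constant, $Q$ is replaced by
\[
\max_{t\ge0}\big(\tau t-\beta^2\xi(t)+\beta^2\theta\chi(t)\big)\ \ge\ Q(\tau)+\beta^2\theta\chi(q(\tau)).
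\]
Equality holds if $\chi$ vanishes near $q(\tau)$, since $q(\tau)$ is then a critical point of the concave function being maximized. In particular it holds on $\supp(\de\alpha)$. Hence $\alpha$ is stationary for $(\zeta,\beta h)$, and its function $G_\zeta$ satisfies $G_\zeta\ge\beta^2\theta\,\chi\circ q$.

Let $\wt G$ belong to $(\wt\beta^2(\xi+\theta e),\wt\beta h)$. Comparing this model with $(\zeta,\beta h)$ in Proposition~\ref{prop:lip} gives
\[
\|\wt G-G_\zeta\|_\infty\le C_2\big(|\wt\beta-\beta|+\eps\theta\big),
\]
where $C_2$ depends only on $K$. By assumption $\wt G(\wt\tau)=0$ for some $\wt\tau$ with $\wt q(\wt\tau)\in I$. We may suppose $|\wt\beta-\beta|<\theta_0$, since otherwise \eqref{eq:claim} is trivial. If $\theta_0$ is small, \eqref{eq:q} then gives $q(\wt\tau)\in I^{\eta/3}$. Thus
\[
\theta/K^2\le G_\zeta(\wt\tau)\le C_2\big(|\wt\beta-\beta|+\eps\theta\big).
\]
Taking $\eps=1/(2C_2K^2)$ proves \eqref{eq:claim}.
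\end{proof}

\section{Stability of Non-Degenerate Phases}\label{sec:phases}

\begin{proof}[Proof of Theorem~\ref{thm:phases}]
For \ref{it:A}, suppose $\tau_0>0$ is an endpoint of an interval component and carries no atom. On the side of $\tau_0$ outside the component, $\alpha$ is then locally equal to $m=f(\tau_0)$. So $W^{(j)}=w_j(\cdot,m)$ on that side. At $(\tau_0,m)$ we have $w_0=w_1=w_2=0$ and $w_3=\kappa\rho>0$. Hence on that side
\[
G(\tau_0+s)=-\kappa(\tau_0)\rho(\tau_0)s^4/24+o(s^4)<0,
\]
which is impossible.

For \ref{it:B}, surround the components of $\supp(\de\alpha)$ by disjoint closed intervals $V_i$, each a neighborhood of its component in $[0,\xi'(1))$. By \ref{it:II} and \ref{it:III}, we can arrange that $W'<0$ on $V_i$ if the component is a point, and $\rho>0$ on $V_i$ if it is an interval. We use the continuity noted after Proposition~\ref{prop:lip}. For any sufficiently close model, the same inequalities hold for $\wt W'$ and $\wt\rho$, and each $V_i$ has positive mass. By \ref{it:I}, all zeros of $\wt G$ lie in $\bigcup_iV_i$.

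If $V_i$ surrounds a point, then $\wt W$ has at most one zero in $V_i$. So $\wt G$ has exactly one zero there, and it is an atom with positive replicon.

If $V_i$ surrounds an interval, then the zeros of $\wt G$ in $V_i$ form a connected set. Otherwise two of them would bound an interval of zero mass, and Lemma~\ref{lem:gap}(b) would give a point of $V_i$ with $\wt\rho\le0$. By weak continuity, this connected set is not a single point. Lemma~\ref{lem:gap}(a) shows that $\de\wt\alpha$ has the smooth positive density $\wt\rho$ on its interior. So it is an interval component of the support and satisfies \ref{it:III}.

Thus the new model is non-degenerate and has the same type.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:moments}}\label{app}

We first compare the solutions of the two PDEs. Let
\[
\mathcal L=\partial_\tau+\tfrac12\partial_{xx}+\tfrac\alpha2(u_1+\wt u_1)\partial_x .
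\]
Subtracting the equations gives $\mathcal L(\wt\Phi-\Phi)=-\frac b2\wt u_1^2$. Since $A'=-b$ and $A(T)=0$, the bounded function $R=\wt\Phi-\Phi-\frac A2\wt u_1^2$ satisfies
\[
\mathcal LR=-\tfrac A2\,\mathcal L(\wt u_1^2),\qquad R(T,\cdot)=0 .
\]
By the PDE for $\wt\Phi$, the function $\mathcal L(\wt u_1^2)$ is a polynomial in $\alpha,\wt\alpha$ and finitely many $u_k,\wt u_k$ with $k\ge1$. So it is bounded together with each of its $x$-derivatives, and so is the drift of $\mathcal L$. The diffusion generated by $\mathcal L$ has additive noise, so all derivatives of its flow are bounded by constants. Differentiating the Feynman--Kac formula for $R$ therefore gives $|\partial_x^kR|\le C_k\|A\|_{L^1}$. Consequently
\begin{equation}\label{eq:uk}
\sup_x|\wt u_k(\tau,x)-u_k(\tau,x)|\le C_k\big(|A(\tau)|+\Delta\big),\qquad k\ge1 .
\end{equation}

Next, drive $X$ and $\wt X$ by the same Brownian motion. Then
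\[
\wt X_\tau-X_\tau=\wt h-h+\int_0^\tau b\,\wt U_1+\int_0^\tau\alpha\,(\wt U_1-U_1).
\]
Integration by parts gives
\[
\int_0^\tau b\,\wt U_1=A(0)\wt u_1(0,\wt h)-A(\tau)\wt U_1(\tau)+\int_0^\tau A\wt U_2\,\de B ,
\]
and this has $L^2$ norm at most $|A(\tau)|+\Delta$. Also $|\wt U_1-U_1|\le|\wt X-X|+C(|A|+\Delta)$ by \eqref{eq:uk}. So $y(\tau)=(\E|\wt X_\tau-X_\tau|^2)^{1/2}$ satisfies
\[
y(\tau)\le|\wt h-h|+|A(\tau)|+C\Delta+\int_0^\tau y .
\]
Gr\"onwall's inequality yields $y(\tau)\le|A(\tau)|+C(\Delta+|\wt h-h|)$. The lemma follows from this and \eqref{eq:uk}, since each $u_k$ is bounded and Lipschitz in $x$.\qed

\end{document}
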